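\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=150mm,textheight=240mm,centering]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}

\newtheorem*{problem}{Problem}
\newtheorem*{gytheorem}{Theorem (Gleason--Yamabe)}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Isom}{\operatorname{Isom}}
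\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\redH}{\widetilde H}
\newcommand{\eps}{\varepsilon}

\title{Isometry groups of CAT spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 22A05, 22E15, 20F65}
\keywords{CAT spaces, isometry groups, Hilbert's fifth problem}

\begin{document}
\begin{abstract}
We show that the conclusion of the Gleason--Yamabe theorem holds for every closed group of isometries of a complete finite-dimensional space with curvature bounded above. Neither the space nor the group need be locally compact. As a consequence, the decomposition theorems of Caprace and Monod extend to non-proper $\CAT(0)$ spaces of finite dimension.
\end{abstract}
\maketitle

\section{Introduction}

Caprace and Monod proved that a proper $\CAT(0)$ space with a sufficiently large isometry group splits into a Euclidean factor, factors whose isometry groups are simple Lie groups, and a factor whose isometry group is totally disconnected \cite[Theorems~1.1 and~1.6, Addendum~1.8]{CapraceMonod}. The Lie groups come from the solution of Hilbert's fifth problem, which applies because the isometry group of a proper space is locally compact.

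Many natural $\CAT(0)$ spaces have finite dimension in the sense of Kleiner \cite{Kleiner} but are not proper. Examples are $\R$-trees, non-discrete Euclidean buildings, locally infinite complexes, and asymptotic cones of $\CAT(0)$ groups. Caprace and Lytchak \cite{CapraceLytchak} extended to such spaces the results of \cite{CapraceMonod} on minimal actions and normal subgroups. The part of the theory that produces Lie groups is not covered there. It requires an answer to the following form of Hilbert's fifth problem.

\begin{problem}
Can the isometry group of a finite-dimensional space with curvature bounded above be approximated by Lie groups if the space is not locally compact? Does the decomposition of Caprace and Monod persist for such $\CAT(0)$ spaces?
\end{problem}

The formulation is ours, and we know of no earlier treatment of either question. We answer both affirmatively. Isometry groups carry the topology of pointwise convergence. An action on a $\CAT(0)$ space is \emph{minimal} if it preserves no nonempty closed convex proper subset. A topological group is \emph{non-archimedean} if its open subgroups form a neighborhood basis of the identity.

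\begin{maintheorem}\label{thm:main}
Let $X$ be a complete $\CAT(0)$ space of finite dimension. Assume that $\Isom(X)$ acts minimally and fixes no point at infinity. Then there is an isometric splitting
\[
                 X=\R^k\times X_1\times\dots\times X_p\times Y,
\]
preserved by all isometries up to permutations of the $X_i$, with the following properties.
\begin{enumerate}
\item Each $\Isom(X_i)$ is a Lie group with finitely many components. Its identity component is simple, noncompact, and has trivial center.
\item The group $\Isom(Y)$ is non-archimedean.
\item If $X$ is geodesically complete and $\Isom(X)$ acts coboundedly, then each $X_i$ is a Riemannian symmetric space of noncompact type.
\end{enumerate}
\end{maintheorem}

Given the results of \cite{CapraceLytchak}, Theorem~\ref{thm:main} reduces to the next statement, which needs neither a global curvature bound nor any assumption on the action. We write $G^\circ$ for the identity component of $G$.

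\begin{maintheorem}\label{thm:lie}
Let $X$ be a complete, locally finite-dimensional space with curvature bounded above, and let $G\subset\Isom(X)$ be a closed subgroup. Then every neighborhood of the identity in $G$ contains a closed subgroup $N$ such that $H=G^\circ N$ is an open subgroup of $G$, the subgroup $N$ is normal in $H$, and
\[
                       H/N\cong G^\circ/(G^\circ\cap N)
\]
is a connected Lie group.
\end{maintheorem}

In particular, several classical properties of locally compact groups hold for $G$.

\begin{maincorollary}\label{cor:consequences}
Let $X$ and $G$ be as in Theorem~\ref{thm:lie}.
\begin{enumerate}
\item The group $G^\circ$ is a pro-Lie group.
\item If $G$ has no small subgroups, or acts freely, then $G$ is a Lie group.
\item If $G$ is totally disconnected, then it is non-archimedean, and the points with open stabilizer are dense in $X$.
\item If $G$ is connected and transitive, then $G$ is a Lie group and $X$ is a manifold.
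\end{enumerate}
\end{maincorollary}

Neither the dimension assumption nor the curvature assumption can be dropped. Moreover, Theorem~\ref{thm:lie} characterizes the complete topological groups that occur; see Remarks~\ref{rem:converse} and~\ref{rem:examples}.

For isometry groups of locally compact separable spaces, approximation by locally compact quotients of open subgroups is due to Kwiatkowska and Solecki \cite{KwiatkowskaSolecki}. The closest result without local compactness is the theorem of Gleason and Palais \cite{GleasonPalais} that finite-dimensional, locally arcwise connected groups are Lie groups. In our setting $G$ may be infinite-dimensional, and the existence of arcs in $G$ is part of what has to be proved.

Local compactness is replaced by the localization of top-dimensional homology classes, a technique used in \cite{KleinerLeeb,LytchakSchroeder,Lytchak}. An embedded ball of top dimension is the support of such a class. Isometries close to the identity do not change the class away from the boundary, so they slide the ball along itself. On a suitable finite subset of the ball we define a map $c$ from $G$ to a vector space that is additive up to a quadratic error. The additivity comes from Reshetnyak's inequality for quadruples. The way we use it, by taking large powers of small elements, goes back to Gleason and Yamabe; see \cite{Tao}.

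Section~\ref{sec:prelim} fixes notation and contains the homological input. Section~\ref{sec:criterion} gives a criterion for a topological group to be approximable by Lie groups. In Section~\ref{sec:reduction}, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:lie}, and the latter from a statement about a single orbit.

That statement is proved in Section~\ref{sec:linearization}. The difficulty is that the ball is only locally invariant. Its translates may branch off from one another, so orbits need not be locally precompact. We attach a subspace of the target of $c$ to each neighborhood of the identity and choose a neighborhood for which its dimension is minimal. Every small isometry can then be imitated on the finite set by a product of arbitrarily small ones. Such products define a new invariant metric on the orbit, and its small balls are totally bounded.

\section{Preliminaries}\label{sec:prelim}

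\subsection{Topological groups}
All topological groups are Hausdorff. Lie groups are finite-dimensional and may have any number of components. A group is called \emph{complete} if it is complete in its two-sided uniformity. If $X$ is a complete metric space, then $\Isom(X)$ and its closed subgroups are complete. Pointwise convergence of isometries is uniform on compact sets. The isometry group of a proper metric space is locally compact.

A group has \emph{no small subgroups} if some neighborhood of the identity contains no nontrivial subgroup. A \emph{pro-Lie group} is a complete group in which every neighborhood of the identity contains a closed normal subgroup with Lie quotient \cite{HofmannMorris}. We use the solution of Hilbert's fifth problem in the following form \cite{Yamabe,Tao}.

\begin{gytheorem}
For every neighborhood $V$ of the identity in a locally compact group $L$, there are an open subgroup $L'\subset L$ and a compact normal subgroup $K$ of $L'$ such that $K\subset V$ and $L'/K$ is a Lie group.
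\end{gytheorem}

\subsection{CBA spaces}
Our reference for upper curvature bounds is \cite{BH}. All $\CAT(\kappa)$ spaces are complete. A \emph{CBA space} is a nonempty metric space in which each point is the center of a closed ball that is $\CAT(\kappa)$ for some $\kappa$. Open and closed balls are denoted by $B_R(x)$ and $\bar B_R(x)$.

In a $\CAT(1)$ space, local geodesics of length less than $\pi$ are geodesics. A ball of radius less than $1/2$ is convex and contractible, and the distance to any of its points is a convex function on it.

\begin{lemma}[Quadruple estimate]\label{lem:quadruple}
Let $p,p',y,y'$ be points of a $\CAT(1)$ space with mutual distances at most $\pi$. Then
\[
 \bigl|\cos d(p',y')-\cos d(p',y)-\cos d(p,y')+\cos d(p,y)\bigr|
 \le d(p,p')\,d(y,y').
\]
\end{lemma}

\begin{proof}
Any four points of a $\CAT(0)$ space with metric $e$ satisfy Reshetnyak's inequality
\[
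 \bigl|e(p',y')^2-e(p',y)^2-e(p,y')^2+e(p,y)^2\bigr|\le2\,e(p,p')\,e(y,y');
\]
see \cite{BergNikolaev}. The Euclidean cone over a $\CAT(1)$ space is $\CAT(0)$ \cite[II.3.14]{BH}. On its unit sphere we have $e^2=2-2\cos d$ and $e\le d$ for the pairs in question.
\end{proof}

\subsection{Geometric dimension}
The \emph{dimension} of a CBA space is the supremum of the covering dimensions of its compact subsets. The space is \emph{locally finite-dimensional} if it is covered by open sets of finite dimension. We need two facts from \cite[Theorems~A and~B]{Kleiner} about a $\CAT(\kappa)$ space $Z$ of finite dimension $n$. Homology is singular, with integer coefficients.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} For all open sets $U\subset V\subset Z$, we have $H_{n+1}(V,U)=0$.
\item\label{K2} For every $\eps>0$, some nonempty open subset of $\R^n$ has a $(1+\eps)$-bi-Lipschitz embedding into $Z$.
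\end{enumerate}

The next lemma says that the class of a top-dimensional ball is detected at each of its interior points. The argument is standard; compare \cite[Section~6]{KleinerLeeb}.

\begin{lemma}\label{lem:support}
Let $W$ be a contractible open subset of a $\CAT(\kappa)$ space of finite dimension $n\ge1$. Let $D\subset W$ be homeomorphic to the closed $n$-ball, with boundary sphere $\partial D$. For every $y\in D\setminus\partial D$, the class of $\partial D$ in $\redH_{n-1}(W\setminus\{y\})$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that it is zero. Since $W$ is contractible, the class $[D]$ vanishes in $H_n(W,W\setminus\{y\})$. Chains have compact images, so $[D]$ already vanishes in $H_n(W,U)$, where $U=W\setminus\bar B_s(y)\supset\partial D$ and $s>0$ is small.

Choose a retraction $f:W\to D$ and put
\[
          V=f^{-1}(D\setminus\{y\})\cup\bigl(W\cap B_s(y)\bigr).
\]
This is an open neighborhood of $D$, and $f(V\cap U)\subset D\setminus\{y\}$. By excision and \ref{K1}, the map
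\[
             H_n(V,V\cap U)\cong H_n(V\cup U,U)\longrightarrow H_n(W,U)
\]
is injective. Hence $[D]$ vanishes in $H_n(V,V\cap U)$. Applying $f$, we find that it vanishes in $H_n(D,D\setminus\{y\})$, which is false.
\end{proof}

\section{A criterion for approximation by Lie groups}\label{sec:criterion}

Curvature plays no role in this section, where $G$ is an arbitrary topological group.

\subsection{Lie charts}

\begin{definition}
A \emph{Lie chart} of $G$ is a continuous homomorphism $\pi:H\to L$ from an open subgroup $H\subset G$ to a Lie group. A \emph{chart neighborhood} is a set $\pi^{-1}(V)$, where $\pi$ is a Lie chart and $V$ is a neighborhood of the identity in $L$.
\end{definition}

Taking products of charts shows that finite intersections of chart neighborhoods are chart neighborhoods. A chart need not be an open map. In a complete group this can be remedied by an inverse limit of Lie algebras, as in the theory of pro-Lie groups \cite{HofmannMorris}.

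\begin{proposition}[Approximation criterion]\label{prop:criterion}
Let $G$ be complete, and assume that every neighborhood of the identity contains a chart neighborhood. Then the conclusion of Theorem~\ref{thm:lie} holds for $G$.
\end{proposition}

\begin{proof}
Choose a set of charts whose chart neighborhoods form a basis at the identity, and let $I$ be the directed set of its nonempty finite subsets. For $i\in I$, let $H_i$ be the intersection of the domains of the charts in $i$. Let $\pi_i:H_i\to L_i$ be their product, where $L_i$ is the closure of the image. For $i\subset j$, the coordinate projection $f_{ij}:L_j\to L_i$ satisfies $f_{ij}\pi_j=\pi_i|_{H_j}$. Put
\[
                      \mathfrak g=\varprojlim\mathfrak l_i,
\]
where $\mathfrak l_i$ is the Lie algebra of $L_i$. Since the spaces $\mathfrak l_i$ are finite-dimensional, the image of $\mathfrak g$ in $\mathfrak l_i$ equals $df_{ij}(\mathfrak l_j)$ for all sufficiently large $j$.

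Let $\xi=(\xi_i)\in\mathfrak g$. Consider the sets $\pi_i^{-1}(V)$, where $i\in I$ and $V$ is a neighborhood of $\exp\xi_i$. They are nonempty, because $\pi_i$ has dense image, and they form a filter base. This filter base is Cauchy in the two-sided uniformity. Its limit $\Exp\xi$ lies in each of the closed subgroups $H_i$ and satisfies
\[
                         \pi_i(\Exp\xi)=\exp\xi_i .
\]
The maps $\pi_i$ define the topology of $\bigcap_iH_i$. Thus $\Exp$ is continuous on finite-dimensional subspaces of $\mathfrak g$, and its values lie in $G^\circ$.

Now take a neighborhood of the identity. It contains $\ker\pi_i$ for some $i$. Choose $j$ such that $df_{ij}(\mathfrak l_j)$ is the image of $\mathfrak g$, and set
\[
       H=\pi_j^{-1}(L_j^\circ),\qquad Q=L_j^\circ/(L_j^\circ\cap\ker f_{ij}).
\]
The subgroup $H$ is open and therefore contains $G^\circ$. The kernel $N$ of the induced homomorphism $\pi:H\to Q$ lies in $\ker\pi_i$.

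By the choice of $j$, some finite-dimensional subspace of $\mathfrak g$ projects isomorphically onto the Lie algebra of $Q$. On this subspace, $\pi\circ\Exp$ is the exponential map of $Q$. Hence $\pi$ has a continuous local section with values in $G^\circ$. As $Q$ is connected, both $\pi$ and $\pi|_{G^\circ}$ are open and surjective. This gives $H=G^\circ N$ and identifies both quotients with $Q$.
\end{proof}

\begin{remark}[The converse]\label{rem:converse}
Let $G$ be a complete group satisfying the conclusion of Theorem~\ref{thm:lie}. Each coset space $G/N$ is a disjoint union of copies of $H/N$, and a left-invariant Riemannian metric on $H/N$ extends to a $G$-invariant one. Take the disjoint union over all $N$ and truncate distances at $1$. The result is a complete, locally finite-dimensional CBA space, and $G$ embeds as a closed subgroup of its isometry group.
\end{remark}

\subsection{From invariant metrics to charts}
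In the next lemma, and for all metrics denoted by $\rho$ below, the value $\infty$ is allowed.

\begin{lemma}\label{lem:metric-chart}
Let $G$ act transitively on a set $P$ with an invariant metric $\rho$, and let $o\in P$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{cond:cont} $\rho(go,o)\to0$ as $g\to1$;
\item\label{cond:ball} for some $s>0$, the open $\rho$-ball of radius $s$ about $o$ is totally bounded.
\end{enumerate}
Then, for every $\eps>0$, the set $\{g:\rho(go,o)<\eps\}$ contains a chart neighborhood.
\end{lemma}

\begin{proof}
The set $U=\{g:\rho(go,o)<s/2\}$ is a symmetric neighborhood of the identity and generates an open subgroup $H$. The $s/2$-neighborhood of a totally bounded subset of $P$ is covered by finitely many balls of radius $s$, so it is totally bounded. By induction, every set $U^ko$ is totally bounded.

For $y,z\in Ho$, let $\rho'(y,z)$ be the infimum of $\sum_l\rho(y_l,y_{l+1})$ over finite sequences from $y$ to $z$ in $Ho$ whose steps are shorter than $s/2$. This is a finite $H$-invariant metric. It satisfies $\rho'\ge\rho$, with equality whenever $\rho<s/2$. Two consecutive steps of total length less than $s/2$ can be merged. Therefore each $\rho'$-bounded set lies in some $U^ko$, and the completion $\Lambda$ of $(Ho,\rho')$ is proper.

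By \ref{cond:cont}, the homomorphism from $H$ to the locally compact group $L=\Isom(\Lambda)$ is continuous. Apply the Gleason--Yamabe theorem to $V=\{l\in L:\rho'(lo,o)<\eps/2\}$. We obtain a Lie chart with values in $L'/K$, defined on the preimage of $L'$. The preimage of $(V\cap L')K$ is a chart neighborhood, and its elements move $o$ by less than $\eps$.
\end{proof}

\section{Reduction}\label{sec:reduction}

The first reduction follows the scheme of \cite{CapraceMonod}, with Theorem~\ref{thm:lie} in place of local compactness.

\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:lie} implies Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
By the de Rham theorem of \cite{FoertschLytchak}, the finite-dimensional space $X$ is the product of a Euclidean space and finitely many irreducible factors, none of which is a line or a point. Isometries preserve this splitting up to permuting isometric factors. The product of the isometry groups of the factors is thus a closed subgroup of finite index in $\Isom(X)$.

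Let $Z$ be one of the irreducible factors and put $G=\Isom(Z)$. A $G$-invariant closed convex subset of $Z$ determines one in each factor isometric to $Z$, and hence an $\Isom(X)$-invariant product subset of $X$. Similarly, a $G$-fixed point at infinity determines a diagonal point at infinity fixed by $\Isom(X)$. Thus $G$ acts minimally on $Z$ and fixes no point at infinity. We use two facts.
\begin{enumerate}[label=(\roman*)]
\item If a group of isometries of $Z$ acts minimally and fixes no point at infinity, then so does each of its nontrivial normal subgroups \cite[Proposition~1.8(iii)]{CapraceLytchak}.
\item A group acting minimally on $Z$ has trivial centralizer in $G$. Indeed, the displacement function of a centralizing isometry is convex and invariant, hence constant. As $Z$ has no Euclidean factor, the isometry is trivial \cite[II.6.15]{BH}.
\end{enumerate}

If $G^\circ$ is trivial, Theorem~\ref{thm:lie} says that $G$ is non-archimedean. Let $Y$ be the product of all factors of this kind. Then $\Isom(Y)$ has an open non-archimedean subgroup, which proves (2).

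Suppose that $G^\circ$ is nontrivial. By (i), applied twice, $G^\circ$ and all its nontrivial normal subgroups act minimally. Fix $z\in Z$ and apply Theorem~\ref{thm:lie} to the neighborhood $\{g:d(gz,z)<1\}$. The normal subgroup $N\cap G^\circ$ of $G^\circ$ has a bounded orbit and so fixes a point. It must be trivial. Hence $G^\circ$ is a connected Lie group, and it is noncompact because it fixes no point.

By (ii), the group $G^\circ$ has no nontrivial abelian normal subgroup, and no two of its nontrivial normal subgroups commute. It is therefore simple with trivial center. Again by (ii), the quotient $G/G^\circ$ embeds in the finite group $\operatorname{Out}(G^\circ)$. This proves (1).

For (3), we first recall why $\ell(g)=d(gz,z)$ is a proper function on $G^\circ$; the argument is from \cite{Cornulier}. Write $G^\circ=KAK$ with $K$ compact. If $\ell$ is not proper, there are elements $a_m\in A$ with $\ell(a_m)\le b$ and a restricted root $\alpha$ with $\alpha(\log a_m)\to\infty$. Conjugation by $a_m^{\mp1}$ contracts the root groups of $\pm\alpha$ to the identity, so $\ell\le2b$ on both. The group $\mathrm{SL}_2(\R)$ is a finite product of its upper and lower unipotent subgroups. Hence $\ell$ is bounded on the coroot subgroup of $\alpha$. The Weyl conjugates of this coroot span the Lie algebra of $A$. Thus $\ell$ is bounded on $A$ and on $G^\circ$, a contradiction.

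Under the assumptions of (3), the space $Z$ is geodesically complete and $G^\circ$ acts coboundedly on it. Since $\ell$ is proper, there is a constant $b'$ such that every bounded subset of $Z$ lies within distance $b'$ of a compact set. For $\lambda\ge1$, the geodesic contraction towards $z$ by the factor $1/\lambda$ is $1/\lambda$-Lipschitz and maps $\bar B_{\lambda R}(z)$ onto $\bar B_R(z)$. So $\bar B_R(z)$ lies within distance $b'/\lambda$ of a compact set, for every $\lambda$. Consequently $Z$ is proper and the action is cocompact.

By \cite[Theorem~1.1]{CapraceMonod}, a proper, geodesically complete $\CAT(0)$ space whose isometry group acts cocompactly without fixed point at infinity is the product of a symmetric space of noncompact type, a Euclidean space, and a space with totally disconnected isometry group. Since $Z$ is irreducible, $Z\ne\R$, and $G^\circ\ne1$, only the first factor is present.
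\end{proof}

The second reduction is to a local statement. For a finite subset $F\subset X$, we give $X^F$ the maximum metric, again denoted by $d$. The inclusion of $F$ defines a point $o_F\in X^F$.

\begin{proposition}[A locally precompact orbit]\label{prop:orbit}
Let $X$ be a CBA space, let $G\subset\Isom(X)$ be a subgroup, and let $O\subset X$ be a nonempty open set of finite dimension. There is a nonempty finite set $F\subset O$ with the following properties.
\begin{enumerate}
\item The orbit $Go_F$ carries an invariant metric $\rho\ge d$ that satisfies conditions \ref{cond:cont} and \ref{cond:ball} of Lemma~\ref{lem:metric-chart}.
\item There is a neighborhood of the identity in $G$ such that every subgroup contained in it fixes $F$ pointwise.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:local-to-global}
Proposition~\ref{prop:orbit} implies Theorem~\ref{thm:lie} and Corollary~\ref{cor:consequences}.
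\end{proposition}

\begin{proof}
Given $x\in X$ and $\eps>0$, apply Proposition~\ref{prop:orbit} to a finite-dimensional open set $O\subset B_\eps(x)$. Lemma~\ref{lem:metric-chart} provides a chart neighborhood whose elements move the points of $F$ by less than $\eps$. They move $x$ by less than $3\eps$. Taking finite intersections, we see that chart neighborhoods form a basis at the identity. Since $G$ is complete, Proposition~\ref{prop:criterion} gives Theorem~\ref{thm:lie}.

Assertion (1) of the corollary is immediate. By Proposition~\ref{prop:orbit}(2), the subgroup $N$ can be chosen to fix a point in any given nonempty open set. If $G$ has no small subgroups or acts freely, we can therefore take $N$ trivial, which proves (2). If $G$ is totally disconnected, then $N=H$ is open, which proves (3). In (4), the subgroup $N$ is normal in $H=G$ and fixes a point, so it is trivial. Thus $G$ is a connected Lie group acting transitively on the Baire space $X$. The open mapping theorem identifies $X$ with the manifold $G/G_x$.
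\end{proof}

\begin{remark}[Examples]\label{rem:examples}
The isometry group of an infinite wedge of planes, joined at their origins, contains an infinite-dimensional torus. So $G^\circ$ need not be a Lie group, even in dimension two. The translation group of $\ell^2$ has no small subgroups and is not a Lie group; hence the dimension assumption is needed. Its closed subgroup $\{x\in\ell^2:kx_k\in\Z\text{ for all }k\}$ has dimension at most one by \cite{Erdos}. This subgroup acts freely on itself, and it is totally disconnected but not discrete. Hence the curvature assumption is needed as well.
\end{remark}

\section{Linearization}\label{sec:linearization}

It remains to prove Proposition~\ref{prop:orbit}. Choose $x\in O$. All sufficiently small closed balls about $x$ lie in $O$, are $\CAT(\kappa)$, and have the same dimension $n$. After rescaling, we fix $R<1/2$ such that $\bar B_R(x)\subset O$ and $\bar B_{R/2}(x)$ are $n$-dimensional $\CAT(1)$ spaces. Put $W=B_R(x)$.

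If $n=0$, the point $x$ is isolated and has open stabilizer, so we can take $F=\{x\}$ and $\rho=d$. From now on, $n\ge1$.

\subsection{The finite set}

\begin{lemma}\label{lem:frame}
There are a compact set $D\subset W$, a nonempty finite set $F\subset D$, numbers $r,a\in(0,1]$, and a neighborhood $\Omega_0$ of the identity in $G$ such that the closed $r$-neighborhood of $F$ lies in $W$ and the following hold.
\begin{enumerate}
\item If $z\in D$, $\dist(z,F)\le r$, and $g\in\Omega_0$, then $gz\in D$.
\item If $y\in F$, $z\in D$, and $d(y,z)\le r$, then
\[
          \max_{p\in F}\,\bigl|\cos d(p,z)-\cos d(p,y)\bigr|\ge a\,d(y,z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_n\in B_1(0)\subset\R^n$ be the vertices of a regular simplex with edges of length one. The edges at each vertex span $\R^n$. Hence there are $t\in(0,1/2]$ and $\theta>0$ such that, for every $i$ and every unit vector $w$, some $j\ne i$ and some choice of sign satisfy
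\begin{equation}\label{eq:simplex}
                        |e_i\pm tw-e_j|\le1-3\theta .
\end{equation}
Choose $0<\eps\le\theta$ such that unit vectors $w,w'$ with $|w-w'|\ge2/(1+\eps)$ satisfy $|w+w'|\le\theta$. By \ref{K2}, there are $\lambda>0$ and a map $\varphi:\bar B_3(0)\to W$ with
\[
        \lambda|u-u'|\le d(\varphi(u),\varphi(u'))\le(1+\eps)\lambda|u-u'|.
\]
Put $D=\varphi(\bar B_3(0))$ and $F=\varphi(\{e_0,\dots,e_n\})$. Choose $0<r<\lambda t$ such that the closed $r$-neighborhood of $D$ lies in $W$. Let $\Omega_0$ consist of the elements of $G$ that move every point of $D$ by less than $r$.

We prove (1) for all $z\in\varphi(B_{3/2}(0))$, which suffices. The set $gD$ is an embedded $n$-ball in $W$. By Lemma~\ref{lem:support}, the sphere $g\,\partial D$ is homologically nontrivial in $W\setminus\{gz\}$. The geodesic homotopy from $\partial D$ to $g\,\partial D$ stays within distance $r<\lambda/2$ of $\partial D$, whereas $\dist(gz,\partial D)>\lambda$. So $\partial D$ is nontrivial in $W\setminus\{gz\}$ as well. Since it bounds $D$, we get $gz\in D$.

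For (2), let $y=\varphi(e_i)$ and assume $z\ne y$. Both $y$ and $z$ lie in $\varphi(B_t(e_i))$. By Lemma~\ref{lem:support}, every null-homotopy in $W$ of the sphere $S=\varphi(\partial B_t(e_i))$ passes through both points. Apply this to the geodesic cones over $S$ with vertices $z$ and $y$; compare \cite{LytchakSchroeder}. We find points
\[
                 q=\varphi(e_i+tw),\qquad q'=\varphi(e_i+tw')
\]
of $S$ with $y\in[q,z]$ and $z\in[y,q']$. Thus $q,y,z,q'$ lie on one geodesic, in this order. In particular, $d(q,q')\ge2\lambda t$. This gives $|w-w'|\ge2/(1+\eps)$, and hence $|w+w'|\le\theta$.

By \eqref{eq:simplex}, one of $e_i+tw$ and $e_i+tw'$ is within distance $1-2\theta$ of some $e_j\ne e_i$. Put $p=\varphi(e_j)$. The corresponding point $q''\in\{q,q'\}$ satisfies
\[
       d(p,q'')\le(1-\theta)\lambda\le d(p,y)-\theta\lambda,
       \qquad d(y,q'')\le\lambda .
\]
We now use the convexity of $d(p,\cdot)$ along $[q,q']$. If $q''=q$, it gives $d(p,z)-d(p,y)\ge\theta\,d(y,z)$. If $q''=q'$, it gives $d(p,z)-d(p,y)\le-\theta\,d(y,z)$. Both $d(p,y)$ and $d(p,z)$ lie in $[\lambda/2,1]$. Therefore (2) holds with $a=\theta\sin(\lambda/2)$.
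\end{proof}

\subsection{An almost additive map}
Write $o=o_F$ and $\|g\|=d(go,o)$ for $g\in G$. Then $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$. Equip $\R^{F\times F}$ with the maximum norm and define
\[
 c:G\longrightarrow\R^{F\times F},\qquad
 c(g)=\bigl(\cos d(p,gy)-\cos d(p,y)\bigr)_{p,y\in F}.
\]
Clearly $|c(g)|\le\|g\|$. Lemma~\ref{lem:quadruple}, applied with $p'=g^{-1}p$ and $y'=hy$, shows that
\begin{equation}\label{eq:additive}
        |c(gh)-c(g)-c(h)|\le\|g\|\,\|h\|\qquad\text{if }\|g\|,\|h\|\le r.
\end{equation}

A lower bound for $|c(g)|$ is only available if $gF\subset D$, and this does not follow from the smallness of $\|g\|$. We therefore keep track of how $g$ is reached from the identity. Below, $\Omega$ always denotes a symmetric neighborhood of the identity in $G$ that is contained in $\Omega_0$.

\begin{definition}
For $\delta\ge0$, let $A(\Omega,\delta)$ be the set of all $g\in G$ for which there is a sequence $1=g_0,g_1,\dots,g_m=g$ with $g_{k+1}\in\Omega g_k$ and $\|g_k\|\le\delta$ for all $k$.
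\end{definition}

If $\delta\le r$, induction along the sequence and Lemma~\ref{lem:frame} give
\begin{equation}\label{eq:lower}
       gF\subset D\quad\text{and}\quad|c(g)|\ge a\|g\|
       \qquad\text{for all }g\in A(\Omega,\delta).
\end{equation}
For $g\in A(\Omega,\delta)$ and $h\in A(\Omega,\delta')$, we have
\begin{equation}\label{eq:products}
   hg\in A\bigl(\Omega,\max\{\delta,\delta'+\|g\|\}\bigr),
   \qquad g^{-1}\in A(\Omega,2\delta).
\end{equation}
For the product, follow the sequence $(g_k)$ by $(h_kg)$. For the inverse, use $(g_{m-k}g^{-1})$.

\subsection{The tangent space}
Let $T(\Omega)\subset\R^{F\times F}$ consist of $0$ and the positive multiples of all limits
\begin{equation}\label{eq:direction}
   \lim_{i\to\infty}\frac{c(g_i)}{|c(g_i)|},
   \qquad g_i\in A(\Omega,\delta_i),\quad c(g_i)\ne0,\quad\delta_i\to0.
\end{equation}
Put $M=2/a$. It is important that this constant does not depend on $\Omega$.

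\begin{lemma}\label{lem:tangent}
For every $v\in T(\Omega)$ with $M|v|\le r$, there is $h\in A(\Omega,M|v|)$ such that
\[
                           |c(h)-v|\le M^2|v|^2 .
\]
Moreover, $T(\Omega)$ is a linear subspace.
\end{lemma}

\begin{proof}
We may assume $v\ne0$. Choose $g_i$ as in \eqref{eq:direction} with limit $v/|v|$, and let $k_i$ be the integer part of $|v|/|c(g_i)|$. Then $k_ic(g_i)\to v$. For large $i$, \eqref{eq:lower} gives $k_i\|g_i\|\le|v|/a$. By \eqref{eq:products} and \eqref{eq:additive}, the power $h_i=g_i^{k_i}$ satisfies
\[
   h_i\in A(\Omega,\delta_i+|v|/a),\qquad
   |c(h_i)-k_ic(g_i)|\le k_i^2\|g_i\|^2\le|v|^2/a^2 .
\]
We can thus take $h=h_i$ with $i$ large.

Let $v,w\in T(\Omega)$. For small $s>0$, choose such elements $h_s$ and $h_s'$ for $sv$ and $sw$. The elements $h_sh'_s$ and $h_s^{-1}$ lie in $A(\Omega,O(s))$, and
\[
       c(h_sh_s')=s(v+w)+O(s^2),\qquad c(h_s^{-1})=-sv+O(s^2).
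\]
Letting $s\to0$, we conclude that $v+w$ and $-v$ belong to $T(\Omega)$.
\end{proof}

Fix $\Omega_1$ such that $T=T(\Omega_1)$ has the smallest possible dimension. Since $T(\Omega)$ is monotone in $\Omega$, we have
\begin{equation}\label{eq:stable}
                 T(\Omega)=T\qquad\text{for all }\Omega\subset\Omega_1 .
\end{equation}

\begin{proposition}[Correction by small isometries]\label{prop:correction}
There is $\delta_0\in(0,r]$ with the following property. For every $g\in A(\Omega_1,\delta_0)$, every $\Omega$, and every $\eta>0$, there is $h\in A(\Omega,4M\|g\|)$ such that $\|hg\|<\eta$.
\end{proposition}

\begin{proof}
By the definition of $T(\Omega_1)$ and compactness of the unit sphere, there is $\delta\in(0,r]$ such that
\[
        \dist(c(g),T)\le\tfrac a4\,|c(g)|\qquad\text{for all }g\in A(\Omega_1,\delta).
\]
Choose $\delta_0>0$ with $(2M+1)\delta_0\le\delta$ and $(4M^2+2M)\delta_0\le a/4$. We may assume $\Omega\subset\Omega_1$.

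Consider any $g\in A(\Omega_1,\delta)$ with $\|g\|\le\delta_0$. Choose $v\in T$ with $|c(g)-v|\le a\|g\|/4$; then $|v|\le2\|g\|$. By \eqref{eq:stable}, we have $-v\in T(\Omega)$. Lemma~\ref{lem:tangent} provides
\[
          h_1\in A(\Omega,2M\|g\|)\quad\text{with}\quad|c(h_1)+v|\le4M^2\|g\|^2 .
\]
By \eqref{eq:products}, the product $h_1g$ again lies in $A(\Omega_1,\delta)$. Hence \eqref{eq:lower} and \eqref{eq:additive} give
\[
   a\|h_1g\|\le|c(h_1g)|
   \le\tfrac a4\|g\|+(4M^2+2M)\|g\|^2\le\tfrac a2\|g\| .
\]

We can therefore repeat the step with $h_1g$ in place of $g$. This yields elements $h_k\in A(\Omega,2^{2-k}M\|g\|)$ with $\|h_k\cdots h_1g\|\le2^{-k}\|g\|$. By \eqref{eq:products}, each product $h_k\cdots h_1$ lies in $A(\Omega,4M\|g\|)$. Take $k$ large.
\end{proof}

\subsection{The chain metric}
An \emph{$\Omega$-chain} in $X^F$ is a finite sequence $y_0,\dots,y_m$ with $y_{k+1}\in\Omega y_k$. For $y,z\in X^F$, let $\rho(y,z)\in[0,\infty]$ be the infimum of all $s$ with the following property: for every $\Omega$ and every $\eta>0$, some $\Omega$-chain of diameter at most $s$ starts at $y$ and ends within distance $\eta$ of $z$.

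\begin{lemma}\label{lem:chain}
The function $\rho$ is a $G$-invariant metric with $\rho\ge d$. It is lower semicontinuous with respect to $d$. For $C=8M+2$, it satisfies
\begin{equation}\label{eq:rho-bound}
             \rho(go,o)\le C\|g\|\qquad\text{for all }g\in A(\Omega_1,\delta_0).
\end{equation}
\end{lemma}

\begin{proof}
The inequality $\rho\ge d$ is clear. Invariance holds because conjugation permutes the neighborhoods of the identity.

If the isometries that produce a chain starting at $y$ are applied to another point $y'$, each point of the chain moves by exactly $d(y,y')$. In particular, the diameter grows by at most $2d(y,y')$. This proves lower semicontinuity. It also allows us to reverse and to concatenate chains whose endpoints match only up to $\eta$. Letting $\eta\to0$ gives symmetry and the triangle inequality.

For \eqref{eq:rho-bound}, take $h$ from Proposition~\ref{prop:correction} and apply its defining sequence to $go$. The resulting $\Omega$-chain stays within distance $(4M+1)\|g\|$ of $o$ and ends within distance $\eta$ of $o$.
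\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbit}]
Every $g\in\Omega_1$ with $\|g\|\le\delta_0$ belongs to $A(\Omega_1,\delta_0)$. So condition \ref{cond:cont} follows from \eqref{eq:rho-bound}.

For condition \ref{cond:ball}, put $s=\delta_0/3$ and let $E$ be the $d$-closure of $A(\Omega_1,s)\,o$. By \eqref{eq:lower}, the set $E$ lies in $D^F$, so it is $d$-compact. By the definition of $\rho$, it contains the open $\rho$-ball of radius $s$ about $o$. If $g,h\in A(\Omega_1,s)$, then $g^{-1}h\in A(\Omega_1,\delta_0)$ by \eqref{eq:products}. Hence
\[
               \rho(go,ho)=\rho(o,g^{-1}ho)\le C\,d(go,ho).
\]
By lower semicontinuity, $\rho\le Cd$ on all of $E$. Thus $E$ is $\rho$-compact, which proves (1).

For (2), let $N$ be a subgroup contained in $\{g\in\Omega_1:\|g\|\le\min(r,a/2)\}$. For $g\in N$, the estimates \eqref{eq:additive} and \eqref{eq:lower} give
\[
                 |c(g^2)|\ge2|c(g)|-\|g\|^2\ge\tfrac32|c(g)| .
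\]
Since $c$ is bounded, it vanishes on $N$. By \eqref{eq:lower}, the group $N$ fixes $F$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lie} and of Corollary~\ref{cor:consequences}]
Propositions~\ref{prop:orbit} and~\ref{prop:local-to-global} give Theorem~\ref{thm:lie} and Corollary~\ref{cor:consequences}. Theorem~\ref{thm:main} follows by Proposition~\ref{prop:reduction}.
\end{proof}

\end{document}
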